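\documentclass{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Incompressible tori and decomposing spheres]{Incompressible tori and decomposing spheres for homogeneous and semi-adequate links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected, prime, homogeneously adequate diagram with at least two crossings represents a prime link. In particular, all homogeneous diagrams and all semi-adequate diagrams are visually prime. We also prove that every incompressible torus in the complement of a non-split homogeneous link contains a loop having non-zero linking number with the link.
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a diagram of a link $K$ on a 2-sphere $S\subset S^3$.
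A {\it state} of $D$ selects at each crossing one of the two smoothings, denoted by $+$ and $-$ (or $A$ and $B$).
The {\it state graph} has a vertex for each resulting circle and a signed edge for each crossing.
Its {\it blocks} are the maximal connected subgraphs without a cut vertex.
The diagram is {\it homogeneously adequate} if, for some state, this graph has no loop and the edges of each block have a single sign (\cite{O2}, \cite{FKP1}).
It is {\it homogeneous} if this holds for the Seifert state of an orientation (\cite{C1}), and {\it $\pm$-adequate}, or {\it semi-adequate}, if this holds for the constant state $\pm$.
It is {\it adequate} if it is both $+$-adequate and $-$-adequate.
Positive diagrams and alternating diagrams are homogeneous.

Ozawa's paper \cite{O1} contains two principal statements on positive knots: their closed incompressible surfaces have non-zero order, and their primeness is visible in positive diagrams.
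Here the {\it order} of a closed surface $F\subset S^3-K$ is the non-negative generator of the image of $lk(\,\cdot\,,K):H_1(F)\to\mathbb{Z}$.
We extend the second statement in full to homogeneously adequate diagrams.
We extend the first to homogeneous links only for tori, and obtain nothing for surfaces of higher genus.

\begin{theorem}\label{torus}
If an oriented link has a connected homogeneous diagram, then every incompressible torus in its complement has non-zero order.
\end{theorem}

The order of a companion torus is the winding number of the pattern. This gives the following.

\begin{corollary}\label{winding}
No satellite knot of winding number zero is homogeneous.
\end{corollary}

A diagram is {\it prime} if every loop in $S$ meeting it transversely in two points has no crossing on one of its sides.
A link is {\it prime} if it is non-trivial and non-split, and every sphere meeting it transversely in two points bounds a ball which meets it in an unknotted arc.
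Our main result is the next theorem.

\begin{theorem}\label{prime}
A connected, prime, homogeneously adequate diagram with at least two crossings represents a prime link.
\end{theorem}

\begin{corollary}\label{factors}
A connected sum of two knots is homogeneous if and only if both summands are homogeneous.
The same holds for $+$-adequate knots, for $-$-adequate knots and for adequate knots.
\end{corollary}

The conclusion of Theorem \ref{prime} is due to Menasco \cite{Me} for alternating diagrams, to Cromwell \cite{C2} for positive braids, and to Ozawa \cite{O1} for positive diagrams.
Feller, Lewark and Orbegozo Rodriguez proved it for homogeneous braids \cite{FLO1}, and then for {\it alternative} diagrams \cite[Theorem 6.2]{FLO2}, which include all of these.
In an alternative diagram, all crossings in a complementary region of the Seifert circles have the same sign, so these are special homogeneous diagrams.
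Futer, Kalfagianni and Purcell \cite{FKP2} treated semi-adequate diagrams under a restriction on the cycles of length two in the state graph.

Theorem \ref{prime} removes these restrictions.
It proves Cromwell's conjecture on visual primeness \cite{C2} for all homogeneous diagrams.
It also answers the question on primeness raised in \cite[Section 5, Problem 2]{O2} and in \cite[Chapter 10]{FKP1}.

The proofs use Menasco's decomposition into upper and lower balls, applied to each block as in \cite{FKP1}, together with the Murasugi decomposition of a state surface \cite{O2}.
The idea of detecting primeness by arcs which veer to one side, and of playing the two signs against each other in a summing disk, comes from \cite{FLO1} and \cite{FLO2}; see also \cite[Appendix A]{I}.
We add two ingredients.
The blocks at a state circle can be rotated about it so that those of the same sign become consecutive (Lemma \ref{model}).
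Moreover, veering can be expressed by an inequality on a single state circle (Lemma \ref{veer}), which requires neither a monodromy nor an orientable spanning surface.

\section{Proof of Theorem \ref{torus}}

We first construct a handle decomposition of the exterior $E(K)$, which serves for both theorems.
Fix a connected diagram $D$ and a state for which it is homogeneously adequate, with state graph $G$.
A block with one edge comes from a nugatory crossing.
Untwisting that crossing contracts the edge and preserves the other blocks and their signs; it takes a Seifert state to a Seifert state.
The trivial knot has no incompressible torus in its complement.
So we assume that $G$ has an edge, and that every block has at least two edges.

Orient the state circles, for the moment arbitrarily.
Let $H\subset S$ be the union of the circles and one flat {\it band} for each crossing.
A band meets two different circles, in arcs called its {\it feet}.
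We recover $K$ by giving each band a half twist, whose handedness is determined by its sign, and replacing its feet by its other two sides.

For a block $B$, let $H_B$ be the union of its circles and bands.
If $C$ is a circle of $B$, then $H_B-C$ is connected, so it lies on one side of $C$.
Let $d(B,C)\subset S$ be the disk on the other side.
These disks and the bands of $B$ cut $S$ into the {\it regions} of $B$, and the feet of $B$ cut $C$ into the {\it gaps} of $B$.
A gap of $B$ may contain feet of other blocks.
Each face of the plane graph $B$ is bounded by a cycle, since $B$ has no cut vertex. Hence:

\medskip
(R) A region of $B$ is a disk which meets each circle of $B$ in at most one gap. The regions on the two sides of a band are different.
\medskip

For each $B$, take a copy of $(S^3,S,H_B)$.
Thicken each $d(B,C)$ to a thin ball with equator $C$, remove the interiors of these balls, and call the result $M_B$.
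The bands and regions of $B$ cut $M_B$ into an {\it upper} and a {\it lower} ball.
Each circle $C$ of $B$ bounds two disks in $\partial M_B$.
Turning about $C$ by the right-hand rule, we enter $M_B$ through one of them, the {\it first} disk, and leave through the other, the {\it last} disk.
The first disk is the lower one if $B$ lies to the left of $C$, and the upper one otherwise.

For each circle $C$, arrange the blocks containing $C$ in a cyclic order $B_1,\ldots,B_k$ of the form
\[
(\text{left},+),\quad(\text{left},-),\quad(\text{right},-),\quad(\text{right},+).
\]
Each entry stands for all blocks with that side and sign, in any order.
Thus the blocks on one side are cyclically consecutive, and so are the blocks of one sign.
Glue the last disk of $M_{B_i}$ to the first disk of $M_{B_{i+1}}$ by a map which is the identity on $C$, where $i\in\mathbb{Z}/k$.
We call the resulting disk $P_i$ a {\it page} of $C$.
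Let $Y$ be the space obtained by doing this at every circle. It contains a copy of $H$.

\begin{lemma}\label{model}
There is an orientation-preserving homeomorphism $Y\to S^3$ which is the identity on $H$.
\end{lemma}

\begin{proof}
We use induction on the number of blocks, and require in addition that the page of a circle $C'$ lying in only one block $B$ is sent to $d(B,C')$.
Call these the end disks. Their interiors miss $H$.
If there is only one block, the gluing simply flattens the removed balls.

Otherwise, take a circle $C$ with $k\ge2$, which we may suppose to be round.
Then $G$ is a union of connected subgraphs $G_i\supset B_i$ $(1\le i\le k)$ which meet only at $C$.
Let $H_i\subset S$ consist of the circles and bands of $G_i$, together with the end disks bounded by those circles.
Apply the inductive hypothesis to $G_i$, and cut the resulting 3-sphere along $d(B_i,C)$.
We get a ball with equator $C$, which contains $H_i$ in its equatorial disk.

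The space $Y$ is obtained by gluing these $k$ balls cyclically.
So it is $S^3$, with each $H_i$ rotated about $C$ through some angle, and only the cyclic order of the rotated pieces matters.
Since the blocks on each side of $C$ are consecutive, all the angles can be taken small.
The sets $H_i-C$ are disjoint in $S$.
Therefore decreasing the angles to zero is an isotopy, and it brings every $H_i$ to its original position.
\end{proof}

We identify $Y$ with $S^3$.
Let $N$ be a regular neighborhood of $H$ containing the twisted bands, and put $V=S^3-\mathrm{int}\,N$.
The pages and regions meet $V$ in disjoint disks, called {\it walls}, which cut $V$ into balls.
For each band $e$, take a properly embedded disk in $N-K$ which cuts the twisted band lengthwise, and let $r_e$ be its boundary.
These disks cut $N$ into a regular neighborhood of $K$.
So $E(K)$ is obtained from $V$ by attaching a 2-handle along each $r_e$, and the walls are the cocores of the 1-handles of $E(K)$.

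Let $e$ belong to $B$ and join $C$ to $C'$.
The loop $r_e$ goes around $C$ at one foot, along one face of the twisted band, around $C'$ at the other foot, and back along the other face.
While going around $C$, it crosses every page of $C$, and one region of every block at $C$ other than $B$. The same happens at $C'$.
Because of the half twist, each of the two arcs along the band passes between the upper and the lower ball of $M_B$, and they do so through the two regions adjacent to $e$.
No other block contains both $C$ and $C'$.
Hence {\it $r_e$ crosses each wall at most once.}

Follow $r_e$ into $M_B$ from the first disk at $C$.
The region that it meets contains the gap just before, or just after, the foot of $e$.
Which of these occurs depends only on the handedness of the twist.
In particular it does not depend on the side of $C$ on which $B$ lies, since a rotation about $C$ preserves both the handedness and the meaning of first, last, before and after.
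Exchanging the names of the two signs if necessary, we have the following rule.

\medskip
($*$) If $B$ has sign $+$, then the arc of $r_e$ entering $M_B$ from the first disk at $C$ meets the region containing the gap just before the foot of $e$. The arc entering from the last disk meets the region containing the gap just after it. If $B$ has sign $-$, then before and after are interchanged.
\medskip

For a point $p$ of a circle $C$ outside the feet, let $m_p\subset\partial V\cap\partial E(K)$ be the meridian of $K$ at $p$.
It crosses once each page of $C$, and one region of each block at $C$.

Let $F$ be a torus or an annulus, and let $g:F\to E(K)$ be a map.
If $F$ is an annulus, we suppose that its boundary is mapped homeomorphically to $m_p\cup m_q$, where $p\ne q$.
We call $g$ {\it standard} if the following conditions hold.

\begin{enumerate}
\item The preimage of the 2-handles consists of disks, called {\it vertices}, each mapped homeomorphically to a parallel copy of a core. The rest of $F$ is mapped into $V$ transversely to the walls.
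\item The preimage of the walls consists of arcs.
\item None of these arcs joins two vertices belonging to the same band.
\end{enumerate}

Suppose that $g$ is standard.
If $F$ is an annulus, we cap it off by two more vertices, the {\it poles} $p$ and $q$.
We call the arcs mapped to pages {\it edges}, and those mapped to regions {\it rungs}.
Each end of an edge in a page of $C$ has a {\it position} on $C$.
This is the foot of the corresponding band, or the point $p$ or $q$ in the case of a pole.
The two ends of an edge have different positions, by (3) and because no $r_e$ or $m_p$ crosses a wall twice.

The vertices and edges cut the surface into {\it faces}.
Each face $f$ is mapped into one $M_B$.
An edge of $\partial f$ is {\it first} or {\it last} according to the disk of $\partial M_B$ in which it lies.
Between consecutive edges of $\partial f$ there is a {\it corner}, which contains exactly one end of a rung.
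There are two kinds of corners.

\begin{itemize}
\item A {\it flat} corner runs along a band of $B$. Its two edges belong to different circles, and the region of its rung is given by ($*$).
\item A {\it cusp} goes around a circle $C$, at a position $x$ in a gap of $B$. One of its edges is first and the other is last, both belong to $C$, and the region of its rung contains $x$.
\end{itemize}

A pole has no flat corner, and every other vertex has exactly two.

\begin{lemma}\label{rung}
No rung joining two flat corners cuts off from a face a disk without cusps.
\end{lemma}

\begin{proof}
An outermost rung in such a disk joins the flat corners at the two ends of one edge.
By ($*$), the region of this rung contains the gaps just before both positions of the edge, or the gaps just after both.
By (R) the two positions coincide, which is impossible.
\end{proof}

\begin{lemma}\label{faces}
If there is at least one vertex, then every face is a disk with two cusps or an annulus without cusps.
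\end{lemma}

\begin{proof}
Every face has a corner, and hence a rung. So a disk face has a cusp by Lemma \ref{rung}.
Suppose that it has only one.
The rung at the cusp ends at a flat corner, and there is no other rung by Lemma \ref{rung}.
Then the flat corner has the same two edges as the cusp.
These belong to one circle, a contradiction.

Thus $\chi(f)-c(f)/2\le0$ for every face $f$, where $c(f)$ is the number of cusps.
Let there be $s$ poles, $v$ other vertices and $a$ edges.
The closed surface has Euler characteristic $s$, whether $s=0$ or $s=2$, so $\sum\chi(f)=a-v$.
There are $2a$ corners, so $\sum c(f)=2a-2v$.
It follows that $\chi(f)=c(f)/2$ for every $f$.
\end{proof}

We now prove Theorem \ref{torus}.
Use the Seifert state, with the circles oriented by $K$.
By \cite{C1}, the Conway polynomial of a link with a connected homogeneous diagram is non-zero.
Consequently $K$ bounds no disconnected Seifert surface without closed components, and $E(K)$ is irreducible.
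Suppose that $F$ is an incompressible torus of order zero.

\begin{lemma}\label{solid}
The torus $F$ bounds a knotted solid torus in $S^3$.
\end{lemma}

\begin{proof}
Let $X_1$ and $X_2$ be the two sides of $F$, and put $K_i=K\cap X_i$.
Since $H_1(F)\cong H_1(X_1)\oplus H_1(X_2)$, any $y\in H_1(X_2)$ is represented by a cycle $l\subset F$ which bounds in $X_1$.
Then $lk(l,K_2)=0$, so $lk(y,K_1)=lk(l,K)=0$.
By Alexander duality $K_1$ is null-homologous in $X_1$, and likewise $K_2$ in $X_2$.
If both were non-empty, $K$ would bound a disconnected Seifert surface.
So one side misses $K$.
This side is not a solid torus, as $F$ is incompressible. Hence the other side is a knotted solid torus.
\end{proof}

An incompressible surface in an irreducible 3-manifold can be isotoped to be normal with respect to a given handle decomposition (Haken; see \cite[Section 3.4]{Ma}).
In particular, it then meets the 2-handles in copies of their cores, and meets the cocore of each 1-handle in arcs which join different passages of 2-handles.
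So we may assume that the inclusion of $F$ is standard.
There is a vertex, because the handlebody $V$ contains no incompressible torus.

\begin{lemma}\label{top}
Some face is an annulus all of whose edges are first.
\end{lemma}

\begin{proof}
Give each page of a circle $C$ the weight $1/k$, where $k$ is the number of pages of $C$.
The weighted intersection number of a loop $l\subset V$ with all pages is $\sum_C lk(l,C)=lk(l,K)$.
It vanishes for loops in $F\cap V$.
Hence we can assign heights to the faces so that the height increases by the weight whenever we leave a face through a last edge.
A highest face has no last edge, and therefore no cusp.
It is an annulus by Lemma \ref{faces}.
\end{proof}

Let $f\subset M_B$ be such a face.
We suppose that $B$ has sign $+$; for the other sign, interchange before and after.

\begin{lemma}\label{core}
The core of $f$ is unknotted in $S^3$, and $F$ induces a non-zero framing on it.
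\end{lemma}

\begin{proof}
By Lemma \ref{rung}, every rung of $f$ joins the two components $l$ and $l'$ of $\partial f$.
Number the rungs cyclically.
Let the $i$-th rung lie in the region $W_i$, with its ends at the bands $e_i$ on $l$ and $e_i'$ on $l'$.
Let the square between the $i$-th and $(i+1)$-st rungs have its edges at the circles $C_i$ on $l$ and $C_i'$ on $l'$.
The squares lie alternately in the upper and the lower ball, and all their edges are first.
So $B$ lies on the same side, left or right, of $C_i$ and of $C_i'$, and this side alternates with $i$.

By ($*$), $W_i$ contains the gap just before each foot of $e_i$ and of $e_i'$.
Condition (3) gives $e_i\ne e_{i+1}$ and $e_i\ne e_i'$.
Hence (R) gives $W_i\ne W_{i+1}$ and $C_i\ne C_i'$.
Go along $\partial W_i$ with $W_i$ on the left.
Each of $e_i$ and $e_i'$ is then traversed from the circle having $B$ on its left to the circle having $B$ on its right.
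Therefore $C_{i-1},C_i,C_{i-1}',C_i'$ are four different circles, and they occur on $\partial W_i$ in this cyclic order or its reverse.

Let $s_i$ be a simple loop in $S$ running through $W_i$, $d(B,C_i)$, $W_{i+1}$ and $d(B,C_i')$.
The loops $s_{i-1}$ and $s_i$ cross an odd number of times in $W_i$, so they also meet elsewhere.
This forces $W_{i-1}=W_{i+1}$. Thus the rungs lie alternately in two fixed regions.

Now $C_i$ determines the parity of $i$, hence $W_{i+1}$, hence $e_{i+1}$ and $C_{i+1}$.
So $l$ runs monotonically around a cycle of the graph $B$, of length $2n>0$, say.
The first disks and twisted bands of this cycle form an annulus.
Since the cycle is planar and its bands have one sign, this annulus is unknotted with $\pm n$ full twists.
These properties may be read in $M_B$, which is a punctured 3-sphere.
The loop $l$ is simple and lies on a parallel copy of the annulus, so it is a core of that copy.
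The face $f$ leaves the copy transversely along $l$, and so induces the same framing $\pm n$.
\end{proof}

A simple loop on the boundary of a knotted solid torus is knotted, unless it is inessential or a meridian.
In those two cases the torus induces the zero framing.
So Lemmas \ref{solid} and \ref{core} contradict each other, and Theorem \ref{torus} is proved.

\begin{remark}
In higher genus a highest face need not be an annulus, and our argument stops.
We were also unable to use the method of \cite{O1}.
Its last step passes from the signs of intersections on $F$ to a linking number.
The relation between these is reversed for adjacent nested arcs in a bridge disk, and we do not see how to handle such arcs.
No proof in the present paper depends on \cite{O1}.
\end{remark}

\section{Proof of Theorem \ref{prime} and Corollary \ref{factors}}

Let $D$ be as in Theorem \ref{prime}.
It has no nugatory crossing, so every block has at least two edges.
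We keep the notation of Section 2, up to and including Lemma \ref{faces}.
By \cite{O2}, a connected homogeneously adequate diagram with at least one crossing and no nugatory crossing represents a non-trivial, non-split link.

We use the primeness of $D$ in the following form.

\begin{lemma}\label{gap}
Let $x$ and $y$ be two points of a circle $C$ outside the feet.
If they lie in the same gap of every block at $C$, then they bound an arc of $C$ containing no foot.
\end{lemma}

\begin{proof}
Every block at $C$ has all its feet on $C$ in one of the two arcs of $C-\{x,y\}$.
So these arcs lie in different components of $H-\{x,y\}$, and there are just two components.
Some loop in $S$ separates them and meets $H$ only in $x$ and $y$.
As $D$ is prime, one side of this loop contains no band.
\end{proof}

Let $A$ be an annulus.
Call a map $g:A\to E(K)$ {\it essential} if it sends $\partial A$ homeomorphically to $m_p\cup m_q$ for some $p\ne q$, and the image of a spanning arc is not homotopic into $\partial E(K)$ relative to its ends.
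The choice of the spanning arc does not matter.

Suppose that $K$ is not prime.
A decomposing sphere meets $E(K)$ in an annulus, which splits $E(K)$ into the exteriors $E_1$ and $E_2$ of two non-trivial, non-split links.
The inclusion of this annulus is essential.
Indeed, $\pi_1E(K)=\pi_1E_1*_{\langle m\rangle}\pi_1E_2$, where $m$ is the meridian.
Closing a spanning arc along $\partial E(K)$ on either side gives longitudes $l_i\in\pi_1E_i$, and $l_i\notin\langle m\rangle$ since $\partial E_i$ is incompressible.
By the normal form theorem, $l_1$ is not in the peripheral subgroup $\langle m,l_1l_2^{-1}\rangle$.

By transversality, there are essential maps satisfying condition (1).
Among these, for all choices of $p$ and $q$, take $g$ with the fewest vertices, and then with the fewest loops in the preimage of the walls.

\begin{lemma}\label{minimal}
The map $g$ is standard.
Moreover, suppose that an edge joins the pole $p\in C$ to a vertex whose position is a foot $a$.
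Then both arcs of $C$ between $p$ and $a$ contain other feet.
\end{lemma}

\begin{proof}
Changing $g$ inside a disk keeps it essential, since a spanning arc can avoid the disk.

A loop in the preimage of a wall has null-homotopic image.
As meridians are non-trivial, it bounds a disk in $A$.
We can map this disk into the wall and push it off, contrary to the choice of $g$. This proves (2).

Suppose that an arc joins two vertices of the same band $e$.
Since $r_e$ crosses the wall of this arc only once, the two vertices read $r_e$ in opposite directions from the same point.
The boundary of a disk neighborhood of the arc and the two vertices therefore crosses a sequence of walls, followed by the inverse sequence.
So it is null-homotopic in $V$, and we can remove both vertices. This proves (3).

Finally, let $a$ be a foot of $e$, and suppose that one arc of $C$ between $p$ and $a$ contains no other foot.
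Follow $K$ from $p$ along this arc and along a side of $e$, to a point $p'\ne q$ just beyond the other foot of $e$.
The corresponding annulus in $\partial E(K)$, between $m_p$ and $m_{p'}$, consists of a pair of pants in $\partial V$ and one copy of the core of the 2-handle of $e$.
Attach this annulus to $g$ along $m_p$.
The new map is essential and has one more vertex, which belongs to $e$.
The given edge now continues along the boundary of its page to that vertex.
So we can remove two vertices as above, again contrary to the choice of $g$.
\end{proof}

For a position $x$ on $C$, order the other positions on $C$ as they are met when we go once around $C$ from $x$.
We write $\le_x$ for this order.

\begin{lemma}\label{veer}
Consider a cusp with position $x\in C$, in a face mapped to $M_B$.
Let $a$ and $b$ be the positions of the other ends of its first and its last edge, respectively.
Then $a\le_x b$ if $B$ has sign $+$, and $b\le_x a$ if $B$ has sign $-$.
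If $a=b$, then this position either lies in the gap of $B$ containing $x$, or is a foot of $B$ at an end of that gap.
\end{lemma}

\begin{proof}
We treat the sign $+$; for the other sign, interchange before and after.
By Lemma \ref{faces}, the face is a disk with two cusps, the given one $u$ and another one $u'$.

Suppose that the rung at $u$ ends at $u'$.
Then there is no flat corner by Lemma \ref{rung}, so $a=b$ is the position of $u'$.
The region of the rung contains both $x$ and $a$.
They lie in the same gap by (R).

Otherwise the rung at $u$ ends at a flat corner $y$, and $y$ is next to $u$ by Lemma \ref{rung}.
Reversing the orientation of $C$ interchanges first and last, reverses $\le_x$, and preserves ($*$).
So we may assume that the edge from $u$ to $y$ is first.
By ($*$) and (R), $x$ lies in the gap just before the foot $a$.
That is, $a$ is the least foot of $B$ in the order $\le_x$.
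This gives the assertion about equality.
It also gives $a\le_x b$ if the last edge at $u$ ends at a flat corner, since $b$ is then a foot of $B$.

There remains the case that the last edge at $u$ ends at $u'$, so that $b$ is the position of $u'$.
The rung at $u'$ ends at a flat corner $y'\ne y$.
By Lemma \ref{rung}, the corners of the face are exactly $u,y,y',u'$, in this order.
The edge from $u'$ to $y'$ is first, because the other edge at $u'$ is last.
So $b$ lies in the gap just before the foot on $C$ of the band of $y'$.
This foot is not $a$, since $y$ and $y'$ are joined by an edge and thus belong to different bands.
Hence $b$ and $x$ lie in different gaps of $B$.
Every position less than $a$ lies in the gap of $x$, and therefore $a<_x b$.
\end{proof}

From now on, let $C$ be the circle containing $p$.

\begin{lemma}\label{equal}
All edges at the pole $p$ have their other ends at the same position.
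\end{lemma}

\begin{proof}
Let $U$ be the set of vertices, including poles, which have a position on $C$.
Each $u\in U$ has exactly one edge in each page $P_i$ of $C$.
Write $x(u)$ for the position of $u$, and $a_i(u)$ for the position of the other end of that edge.
We compare the $a_i(u)$ in the order $\le_{x(u)}$.
Unless $u$ belongs to a band of $B_i$, its edges in $P_{i-1}$ and $P_i$ are the first and the last edge of a cusp in $M_{B_i}$.

If all blocks at $C$ have one sign, then the sequence $a_0(p),\ldots,a_k(p)=a_0(p)$ is monotone by Lemma \ref{veer}, and hence constant.

Otherwise, by our choice of the cyclic order, we can number the blocks so that $B_1,\ldots,B_j$ have sign $+$ and $B_{j+1},\ldots,B_k$ have sign $-$.
Lemma \ref{veer} gives
\begin{align}
&a_0(u)\le a_1(u)\le\cdots\le a_j(u)
&&\text{unless $u$ belongs to a $+$ band,}\label{up}\\
&a_0(u)=a_k(u)\le a_{k-1}(u)\le\cdots\le a_j(u)
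&&\text{unless $u$ belongs to a $-$ band.}\label{down}
\end{align}
In particular $a_0(u)\le a_j(u)$ for every $u\in U$.

Shrink each foot to a point, and give $C$ length one.
For positions $x\ne y$, let $\ell(x,y)$ be the length of the positively directed arc from $x$ to $y$.
Then $\ell(x,y)+\ell(y,x)=1$.
The edges in any one page divide $U$ into pairs with different positions, so
\[
\sum_{u\in U}\ell\bigl(x(u),a_0(u)\bigr)=\frac{|U|}{2}=\sum_{u\in U}\ell\bigl(x(u),a_j(u)\bigr).
\]
Each term on the left is at most the corresponding term on the right.
Hence $a_0(u)=a_j(u)$ for all $u$.
Both \eqref{up} and \eqref{down} apply to the pole $p$, so all the $a_i(p)$ are equal.
\end{proof}

Let $a$ be this common position.
The pole $p$ has a cusp for every block $B$ at $C$.
So, by Lemma \ref{veer}, for every such $B$ the position $a$ lies in the gap of $B$ containing $p$, or is a foot of $B$ at an end of that gap.

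Suppose that $a$ is a foot, belonging to a block $B_0$.
Take a point $p_0$ very close to $a$, in the gap of $B_0$ containing $p$.
Then $p$ and $p_0$ lie in the same gap of every block at $C$.
By Lemma \ref{gap}, some arc of $C$ between $p$ and $a$ contains no other foot.
This contradicts Lemma \ref{minimal}.

Hence $a=q$.
By Lemma \ref{gap} again, $p$ and $q$ bound an arc $I\subset C$ containing no foot.
An edge at $p$ is now a spanning arc of $A$ which is mapped into a page.
The page is a disk, so this arc is homotopic, relative to its ends, to the boundary arc of the page along $I$.
That arc lies in $\partial E(K)$, because $I$ contains no foot.
This contradicts the fact that $g$ is essential, and Theorem \ref{prime} is proved.

\begin{proof}[Proof of Corollary \ref{factors}]
A state graph of a connected sum of diagrams is a one-point union of state graphs of the summands.
So the sum has one of the listed properties if and only if both summands have it.
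This proves that the properties pass to connected sums of knots.

Conversely, take a diagram of $K_1\#K_2$ with one of the properties, and cut it into prime diagrams.
Each piece has the property.
By Theorem \ref{prime}, each piece represents a prime knot, or has at most one crossing and represents the trivial knot.
By the uniqueness of prime decompositions \cite{S}, every prime factor of $K_1$ or $K_2$ is represented by one of the pieces.
Connected sums of these pieces are the required diagrams of $K_1$ and $K_2$.
\end{proof}

\end{document}
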